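\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\RZ}{\mathbb R/\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Le}{\mathcal L}
\newcommand{\G}{\mathcal G}
\newcommand{\dd}{\mathfrak d}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[De Giorgi's regularization beyond singularities]{De Giorgi's regularization of the curve shortening flow beyond singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
De Giorgi proposed to continue mean curvature flow past its singularities as the limit of the gradient flows of area plus a small higher order energy. Convergence has been known only before the first singular time. We solve the problem for closed immersed plane curves and the energy $\int(1+\frac{\eps^2}2\kappa^2)\,ds$. The regularizing energy tends to zero uniformly in time, and the whole family of flows converges. The limit is an integral Brakke flow and coincides with the flow through singularities of Altschuler and Grayson. The proof combines estimates at a fixed time, uniform in $\eps$, with an almost monotone functional that bounds the number of microscopic loops.
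\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the limit $\eps\downarrow0$ of the negative $L^2$-gradient flow of
$$
 \mathcal E_\eps(\gamma)=\int_{\RZ}\Big(1+\frac{\eps^2}{2}\kappa^2\Big)\,ds
$$
on regular closed curves $\gamma:\RZ\to\R^2$. We write $s$ for arc-length, $\Le(\gamma)$ for the length, $\tau$ for the unit tangent and $\nu=\tau^\bot$ for the unit normal. The curvature is defined by $\partial_s\tau=\kappa\nu$. The flow is
\begin{equation}\label{eq:flow}
 \partial_t\gamma=v\nu,\qquad v=\kappa-\eps^2\big(\partial_s^2\kappa+\tfrac12\kappa^3\big).
\end{equation}
For every smooth regular initial curve $\gamma_0$ it has a smooth solution $\gamma^\eps_t$ for all $t\ge0$ \cite{Polden,DKS}. For $\eps=0$ it is the curve shortening flow, which can become singular before the curve disappears.

Following a proposal of De Giorgi \cite{DeGiorgi}, Bellettini, Mantegazza and Novaga \cite{BMN} proved that $\gamma^\eps$ converges to the curve shortening flow before the first singular time. They left open what the limit is afterwards. We answer this question.

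The limit is described by a construction of Altschuler and Grayson \cite{AG}. For a smooth map $g:\RZ\to\R^2$ and $\alpha>0$, the curve $x\mapsto(g(x),\alpha x)$ in $\R^2\times\R/\alpha\mathbb Z$ is called a \emph{ramp}. By \cite{AG}, its curve shortening flow is smooth for all $t\geq0$ and consists of ramps, which we write as $(S^\alpha_tg(x),\alpha x)$. Their flow through singularities is the limit of $S^\alpha_t\gamma_0$ as $\alpha\downarrow0$. We denote by $[g]$ the current $\omega\mapsto\int g^*\omega$. A \emph{classical solution} is a smooth family of regular closed curves with normal velocity $\kappa$.

\begin{theorem}\label{thm:main}
Let $\gamma_0$ be a smooth regular closed plane curve, and let $\gamma^\eps$ solve \eqref{eq:flow} with initial curve $\gamma_0$. Then the following holds as $\eps\downarrow0$.
\begin{enumerate}[label=(\roman*)]
\item $\sup_{t\ge0}\eps^2\int_{\gamma^\eps_t}\kappa^2\,ds\to0$.
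\item For every $t\ge0$ the following weak limits exist and agree:
$$C_t:=\lim_{\eps\downarrow0}\,[\gamma^\eps_t]=\lim_{\alpha\downarrow0}\,[S^\alpha_t\gamma_0].$$
\item Let $U\subset(0,\infty)$ be the union of all open intervals on which $C_t=[\Gamma_t]$ for a classical solution $\Gamma$. Then $U$ is a subset of full measure of an interval $(0,t_*)$ with $0<t_*<\infty$. For every $t\in U$ we have $\gamma^\eps_t\to\Gamma_t$ in $W^{1,p}$ for all $p<\infty$, if the curves are parametrized with constant speed from suitable base points. For $t>t_*$ we have $\mathcal E_\eps(\gamma^\eps_t)\to0$.
\item The length measures of $\Gamma_t$, $t\in U$, extend to an integral Brakke flow on $[0,\infty)$ that starts from $\gamma_0$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Altschuler and Grayson show that their flow has only finitely many singular times, so $(0,t_*)\setminus U$ is in fact finite. We do not use this.
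\item In (iii) one cannot replace $W^{1,p}$ by $C^1$. The flow \eqref{eq:flow} preserves the rotation index, whereas the index of $\Gamma_t$ changes when, for instance, the inner loop of a lima\c con contracts.
\end{enumerate}
\end{remark}

We follow the scheme by which Blatt, Hopper and Vorderobermeier \cite{BHV} remove a higher order regularization from the $p$-elastic flow. They freeze the time and read the flow as a stationary equation with right-hand side in $L^2$. This gives a regularity estimate that depends on the dissipation but not on $\eps$. They deduce that the regularizing energy is negligible and that the reparametrized curves converge strongly.

Here the estimate at a fixed time is an $H^1$ bound for the stress vector (Section \ref{sec:reg}). As length is not strictly convex, this bound does not control the tangent. For example, a circle of radius $\eps/\sqrt2$ covered about $1/\eps$ times is stationary, and half of its energy is bending energy. So we have to show that singularities do not produce that many loops. This is the main new step, and it is carried out in Section \ref{sec:apriori}. We pass to the limit in Section \ref{sec:conv} and identify the limit in Section \ref{sec:ident}.

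De Giorgi formulated his program for submanifolds of any dimension. Its first part, the absence of singularities in the regularized flows, was established by Mantegazza \cite{Mantegazza} and by Eminenti and Mantegazza \cite{EM}. The convergence theorem of \cite{BMN} holds in every dimension and codimension. Bellettini, Lorenzini, Novaga and Scala recently proved its analogue for plane curves with fixed ends, again before the first singularity \cite{BLNS1}. They also studied the concentration of curvature for the static problem \cite{BLNS2}. Other ways to continue the curve shortening flow are due to Brakke \cite{Brakke}, Angenent \cite{Angenent} and Deckelnick \cite{Deckelnick}. Our argument uses the structure of planar elasticae, and it leaves De Giorgi's problem open for space curves and in higher dimensions.

Several of our tools come from elsewhere. The use of the action of a periodic orbit is suggested by Whitham's modulation theory \cite{Whitham}. The description of fine oscillations by invariant measures is in the spirit of Alberti and M\"uller \cite{AM}. The planar version of Lemma \ref{lem:contraction} is in \cite[Section 3]{ZOKA}, and ramps were combined with area estimates by Perelman \cite{Perelman}.

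\section{The regularized flow}\label{sec:reg}

Throughout, $0<\eps\le1$ and $E_0=\mathcal E_1(\gamma_0)$. Constants $C$ may depend on $\gamma_0$ but not on $\eps$.

\subsection{Evolution equations and estimates at a fixed time}

Along a curve we put $k=\eps\kappa$, and a prime means $\eps\partial_s$. Thus $\eps v=k-k''-\frac12k^3$. The energy measure, the energy and the dissipation are
$$
 dm=(1+\tfrac12k^2)\,ds,\qquad E=\int dm,\qquad D=\int v^2\,ds .
$$
A subscript $m$ denotes the derivative with respect to $dm$. We define the stress $T$, its modulus $\rho=|T|$, and an auxiliary field $Z$ by
$$
 T=(1-\tfrac12k^2)\tau-k'\nu,\qquad Z=(1+\tfrac32k^2)\nu+2k'\tau .
$$
For a function $u$ along the curve we set
$$
 J[u]=ku'-k'u,\qquad Lu=u''''-\big((1-\tfrac52k^2)u'\big)'+\big(3k^2-\tfrac12k^4+3k'^2\big)u .
$$

\begin{lemma}
Along every curve and for every function $u$ we have
\begin{gather}
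 \partial_sT=v\nu,\qquad T+(k\nu)'=(1-\tfrac32k^2)\tau,\label{eq:T}\\
 (1+\tfrac12k^2)u\nu-J[u]\tau=uZ-(ku\tau)'.\label{eq:Z}
\end{gather}
Along the flow \eqref{eq:flow},
\begin{equation}\label{eq:dm}
 \partial_t(dm)=\big(-v^2+\partial_sJ[v]\big)\,ds,\qquad \partial_tE=-D,\qquad\int_0^\infty D\,dt\le E_0 .
\end{equation}
If $\eps=1$ and a curve moves with an arbitrary velocity $u\nu$, then
\begin{equation}\label{eq:var}
\begin{gathered}
 \partial_t(ds)=-ku\,ds,\qquad \partial_t(\psi')=(\partial_t\psi)'+ku\psi',\qquad \partial_tk=u''+k^2u,\\
 \partial_tv=-Lu+4kvu .
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Equations \eqref{eq:T} and \eqref{eq:Z} follow from $\tau'=k\nu$ and $\nu'=-k\tau$. The first line of \eqref{eq:var} is \cite[Lemma 2.1]{DKS}. After scaling it gives
$$\partial_t(dm)=\big(-v^2+\eps^2(\kappa\,\partial_s^2v-v\,\partial_s^2\kappa)\big)ds,$$
which is \eqref{eq:dm}. For $\eps=1$ it also gives
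\begin{align*}
 \partial_tv&=(1-\tfrac32k^2)\partial_tk-(\partial_tk)''-(kk'u)'-kk''u\\
 &=-u''''+\big((1-\tfrac52k^2)u'\big)'+\big(k^2-\tfrac32k^4-3k'^2-4kk''\big)u .
\end{align*}
Now insert $k''=k-\frac12k^3-v$.
\end{proof}

The identity $\|\partial_sT\|_{L^2}^2=D$ and the next lemma take the place of the higher regularity estimate of \cite{BHV}.

\begin{lemma}\label{lem:fixed}
If $E\le E_0$, then $k^2+|k'|+|Z|\le C(1+\rho)$ and
$$
 \|T\|_{L^\infty}\le C(1+D^{\frac12}),\quad \int|v|(1+\rho)\,ds\le C(1+D^{\frac34}),\quad\int|kv|\,dm\le C(1+D).
$$
\end{lemma}

\begin{proof}
The pointwise bound is clear from the definition of $T$. By \eqref{eq:T},
$$
 E-2\Le=-\int T\cdot\tau\,ds=\int v\nu\cdot(\gamma-\gamma(0))\,ds\le\Le^{\frac32}D^{\frac12}
$$
and $|\int T\,ds|\le3E$. Hence $\|T\|_{L^\infty}\le3E/\Le+(\Le D)^{1/2}\le6+4(\Le D)^{1/2}$. Testing the second identity in \eqref{eq:T} with $T$ gives
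$$
 \int\rho^2\,ds\le3E\|T\|_{L^\infty}+\eps\int kv\,ds\le C(1+D^{\frac12}).
$$
The remaining estimates follow from the Cauchy--Schwarz inequality and $\|k\|_{L^\infty}\le C(1+D^{1/4})$.
\end{proof}

\subsection{Elasticae and their averages}

The state $z=(\tau,k,k')\in S^1\times\R^2$ of a curve satisfies
\begin{equation}\label{eq:ode}
 z'=X(z)-\eps v\,(0,0,1),\qquad X(z)=(k\nu,\,k',\,k-\tfrac12k^3).
\end{equation}
The orbits of $X$ are the elasticae. The stress is a function of $z$ and is constant along them. Write $T=\rho e$ with $|e|=1$, and $\tau=\cos\vartheta\,e+\sin\vartheta\,e^\bot$. The states with stress $T$ form the set
$$
 \mathcal O_T=\{k^2=2(1-\rho\cos\vartheta),\ k'=\rho\sin\vartheta\}.
$$
For $\rho<1$ it consists of two periodic orbits, one for each sign of $k$. For $\rho>1$ it is one periodic orbit, and a shift by half a period maps $(\vartheta,k,k')$ to $(-\vartheta,-k,-k')$. For $\rho=1$ it consists of the rest point $(e,0,0)$ and two homoclinic orbits.

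Let $\av\cdot$ be the mean with respect to an $X$-invariant probability measure on $\mathcal O_T$. For $\rho=1$ this measure is the Dirac mass at the rest point. For $\rho\ne1$ the law of $\vartheta$ is proportional to $d\vartheta/|k|$. In both cases the law of $\vartheta$ is even and depends only on $\rho$. So we can define $\sigma(\rho)$ and $\beta(\rho)$ by
$$
 \sigma=\av{1+\tfrac12k^2}^{-1},\qquad\sigma\av\tau=\beta e .
$$
These are the length and the displacement per unit of energy. We have $\sigma(1)=\beta(1)=1$, and $\sigma<1$ for $\rho\ne1$. From $1+\frac12k^2=2-\rho\cos\vartheta$ and $T=\av{(1-\frac32k^2)\tau}$ we get
\begin{equation}\label{eq:sigma}
 2\sigma=1+\rho\beta,\qquad|\beta|\le\sigma,\qquad(1+\rho)\sigma\le4 .
\end{equation}
Consider the action
$$
 a(\rho)=\int_0^{2\pi}\sqrt{2(1-\rho\cos\vartheta)_+}\,d\vartheta,\qquad\rho\ge-1,
$$
and denote derivatives of functions of one real variable by dots. For $\rho\neq1$ the integrals of $k^2$ and $\cos\vartheta$ against $d\vartheta/|k|$ are $a$ and $-\dot a$. Since $1+\frac12k^2=k^2+\rho\cos\vartheta$, it follows that
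\begin{equation}\label{eq:beta}
 \beta=\frac{-\dot a}{a-\rho\dot a},\qquad1-\rho\beta=\frac a{a-\rho\dot a}>0,\qquad\dot\beta=\frac{-a\ddot a}{(a-\rho\dot a)^2}.
\end{equation}
We extend $\beta$ to an odd function on $[-1,1]$. As $a$ is even there, \eqref{eq:beta} holds whenever $|\rho|\ne1$.

\begin{lemma}\label{lem:beta}
The function $\beta$ is continuous on $[-1,\infty)$. It is analytic away from $\pm1$ and Lipschitz outside any neighborhood of these points. It maps $[-1,1]$ onto itself, with $\dot\beta>0$ on $(-1,1)$. The function $h=(1-\rho\beta)\dot\beta$ satisfies
\begin{equation}\label{eq:h}
 h(\rho)\ge\frac{\beta(\rho)}\rho\quad\text{for }0<|\rho|<1,\qquad h(\rho)\le|\beta(\rho)|\quad\text{for }\rho>1 .
\end{equation}
\end{lemma}

\begin{proof}
The function $g=(1-\rho\cos\vartheta)^{1/2}$ satisfies
$$4(1-\rho^2)\,\partial_\rho(\rho\,\partial_\rho g)+\rho g=-2\,\partial_\vartheta(\sin\vartheta/g).$$
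For $|\rho|<1$ we integrate this over a period. For $\rho>1$ we integrate it over a complex contour around the segment of $(0,2\pi)$ on which $\rho\cos\vartheta\le1$. In both cases we find that $a$ is analytic and
\begin{equation}\label{eq:a}
 \ddot a+\frac{\dot a}\rho=-\frac a{4(1-\rho^2)} .
\end{equation}
Since $a$ is positive and continuous, $\dot a\to-\infty$ as $\rho\to1$ from either side. Hence $\beta\to1$. On $(-1,1)$ we have $\ddot a<0$ by differentiation under the integral, so $\dot\beta>0$. Put $x=\rho\beta\in(-1,1)$. Then \eqref{eq:beta} and \eqref{eq:a} give
\begin{equation}\label{eq:riccati}
 \dot\beta=(1-x)\Big(\frac{1-x}{4(1-\rho^2)}-\frac x{\rho^2}\Big),
\end{equation}
which yields the Lipschitz bound for large $\rho$.

Let $0<\rho<1$, $y=x/(1-x)=-\rho\dot a/a>0$ and $\xi=\rho^2/(1-\rho^2)$. By \eqref{eq:riccati}, the first inequality in \eqref{eq:h} is equivalent to
$$\Phi(y):=8y+8y^2+4y^3\le\xi .$$
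We have $\rho\dot y=\xi/4+y^2$ and $\rho\dot\xi=2\xi(1+\xi)$. Hence $y=\frac18\xi-\frac{15}{256}\xi^2+O(\xi^3)$ and $\Phi(y)=\xi-\frac{11}{32}\xi^2+O(\xi^3)$. So the inequality is strict for small $\rho$. Wherever it holds, we have $y\le\xi/8$, $y^2\le\xi/8$ and $\dot\Phi(y)\le8+2\xi$, and therefore
$$
 \rho\frac d{d\rho}\big(\xi-\Phi(y)\big)\ge2\xi(1+\xi)-(8+2\xi)\Big(\frac\xi4+y^2\Big)\ge\frac98\xi^2>0 .
$$
Thus it holds on all of $(0,1)$, and by symmetry on $(-1,0)$.

Let $\rho>1$. If $\beta\ge0$, then $h<0$ by \eqref{eq:riccati}. Otherwise put $b=-x>0$. From $2|\beta|\le1-b$ we get $b\le\rho/(\rho+2)$. This implies $(3-\rho)b\le1$, because $\rho(3-\rho)\le\rho+2$. Hence
$$
 h\le\frac{(1+b)^2}4\cdot\frac{3b-1}{\rho^2}\le\frac b\rho=|\beta| .\qedhere
$$
\end{proof}

Next we compute the energy flux carried by a periodic solution of $Lu=0$.

\begin{lemma}\label{lem:jacobi}
Suppose that $\beta(\rho)\ne0$. Let $u$ be a function on the support of $\av\cdot$. If $\rho\ne1$, assume that $Lu=0$ along each orbit in this support. Let $w\cdot\nu$ be the $L^2$-projection of $u$ onto the span of the components of $\nu$, and write $w=w_1e+w_2e^\bot$, with $w_1=0$ if $\rho=1$. Then
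$$\sigma\av{uZ}\cdot e^\bot=w_2 .$$
If moreover $\rho\ne1$ and $\ddot a(\rho)\ne0$, then $\sigma\av{uZ}\cdot e=(1-\rho\beta)w_1$.
\end{lemma}

\begin{proof}
For $u=w\cdot\nu$ the left-hand side of \eqref{eq:Z} is $(1+\frac12k^2)w-(T\cdot w)\tau$. Taking means gives $\sigma\av{uZ}=w-\rho\beta w_1e$, so both claims hold for such $u$. This covers $\rho=1$.

Let $\rho\ne1$. The matrix $\av{\nu\otimes\nu}$ does not depend on the measure, so by linearity it suffices to treat a single orbit. Scale to $\eps=1$. Let $c_T:\R\to\R^2$ be the corresponding elastica, parametrized by arc-length with $c_T(0)=0$ and $\vartheta(0)=\pi$. This curve and the period $\ell$ of its state depend smoothly on $T$, and
\begin{equation}\label{eq:period}
 c_T(s+\ell)=c_T(s)-n\,\dot a(\rho)\,e ,
\end{equation}
where $n=1$ for $\rho<1$ and $n=2$ for $\rho>1$.

By \eqref{eq:var}, the functions $w\cdot\nu$ and $u_\zeta=\nu\cdot\partial_r c_{T+r\zeta}|_{r=0}$, with $w,\zeta\in\R^2$, solve $Lu=0$. The normal variation $w\cdot\nu+u_\zeta$ changes the stress at the rate $\zeta$, because tangential variations do not change a constant field. So these functions form a space of dimension four, and every solution is of this form. Differentiating \eqref{eq:period} gives
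$$
 u_\zeta(s+\ell)-u_\zeta(s)=-n\,\nu(s)\cdot\Big(\ddot a\,(\zeta\cdot e)\,e+\frac{\dot a}\rho\,(\zeta\cdot e^\bot)\,e^\bot\Big).
$$
Our $u$ is $\ell$-periodic and $\dot a\ne0$, so $\zeta\cdot e^\bot=0$. If $\ddot a\ne0$, then $\zeta=0$ and we are done.

If $\ddot a=0$, then $\rho>1$ and the coefficients of $L$ have period $\ell/2$. Split $u=u_++u_-$ into solutions with $u_\pm(s+\ell/2)=\pm u_\pm(s)$. The functions $Z\cdot e^\bot$ and $\nu\cdot e^\bot=\cos\vartheta$ have period $\ell/2$, and $w_2=\av{u\cos\vartheta}/\av{\cos^2\vartheta}$. So $u_-$ contributes to neither side of the first claim. Under the variation $u_+$, the rates of change of $k$ and $k'$ have period $\ell/2$ by \eqref{eq:var}. Hence the rate of change of $\rho^2=(1-\frac12k^2)^2+k'^2$ changes sign under a shift by $\ell/2$. It is also the constant $2T\cdot\zeta$. So $\zeta=0$ for $u_+$, and the first claim follows.
\end{proof}

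\section{A priori estimates for the regularized flow}\label{sec:apriori}

In this section we show that no energy is stored in small oscillations. We first choose a parametrization in which the flows are compact.

\subsection{Parametrization by energy}

Define diffeomorphisms $Y(t,\cdot)$ of $\RZ$ by $\partial_xY\,dx=dm/E$, $Y(0,0)=0$ and $E\,\partial_tY(t,0)=J[v](t,0)$. By \eqref{eq:dm},
$$
 E\,\partial_tY=J[v]-B,\qquad B=\int_0^xv^2\,ds-\frac DE\int_0^xdm,\qquad|B|\le D .
$$
Define $f^\eps$ by $f^\eps(t,Y(t,x))=\gamma^\eps(t,x)$. In the new variable $y$ we have $dm=E\,dy$ and $|f^\eps_m|\le1$. For $\phi\in C^1(\RZ,\R^2)$, equation \eqref{eq:Z} gives
$$
 E\,\frac d{dt}\int f^\eps\cdot\phi\,dy=\int\phi\cdot(vZ+B\tau)\,ds+\eps\int kv\,\tau\cdot\phi_m\,dm .
$$
Suppose that $E\ge c>0$ on $[0,t_1]$. By Lemma \ref{lem:fixed} the right-hand side is bounded there by $C(c)\|\phi\|_{C^1}(1+D)$. Taking $\phi$ constant shows that $f^\eps$ is bounded. Now take $\phi=f^\eps(t)-f^\eps(\bar t)$ and use
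\begin{equation}\label{eq:interp}
 \|\phi\|_{L^\infty}^3\le C\|\phi\|_{L^2}^2\|\phi\|_{W^{1,\infty}} .
\end{equation}
For $t,\bar t\in[0,t_1]$ this gives
\begin{equation}\label{eq:time}
 \|f^\eps(t)-f^\eps(\bar t)\|_{L^\infty}^3\le C(c,t_1)\big(|t-\bar t|+|E(t)-E(\bar t)|\big).
\end{equation}

Let $\eps_j\to0$, and mark the corresponding quantities by the index $j$. From now on $E(t)$ denotes the limit of $E_j(t)$. By Helly's theorem it exists for all $t$ along a subsequence. Let $I=\{t\geq0:E(t)>0\}$. Take a countable dense subset of $I$ that contains the jumps of $E$. By the Arzel\`a--Ascoli theorem a further subsequence of $f_j(t)$ converges for $t$ in this set. Then \eqref{eq:time} shows that
$$
 f_j(t)\to f(t)\quad\text{uniformly on $\RZ$, for every }t\in I .
$$
The limit satisfies \eqref{eq:time} and $|f_m|\le1$, where $dm=E(t)\,dy$.

\begin{theorem}[Vanishing of the regularizing energy]\label{thm:defect}
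For every $t\in I$ we have $|f_m(t)|=1$ almost everywhere. Along a subsequence, $E_j(t)-\Le(\gamma_j(t))\to0$ locally uniformly in $t\in[0,\infty)$.
\end{theorem}

The rest of this section contains the proof.

\subsection{The velocity at a typical time}

\begin{lemma}\label{lem:typical}
Along a subsequence, for almost every $t$ and every $K\in\N$,
$$1_{\{D_j(t)\le K\}}\,\|Lv_j(t)\|_{L^2(ds)}\to0 .$$
\end{lemma}

\begin{proof}
Let $\Pi=\int(Lv)^2ds$. Fix $K$, a number $S\ge1$, and a time $t_0$ with $D(t_0)\le K$. Consider the rescaled flow $\eps^{-1}\gamma^\eps(t_0+\eps^2t)$, which solves \eqref{eq:flow} with $\eps=1$. For this flow put
$$d=\int v^2\,ds,\qquad b=\int v\,Lv\,ds,\qquad p=\int(Lv)^2\,ds .$$
In terms of the original flow, $d=\eps D$ and $p=\eps\Pi$. At $t=0$ we have $d\le K\eps$, and $|k|\le M=M(K)$ by Lemma \ref{lem:fixed}.

Let $[0,S']\subset[0,S]$ be the largest interval on which $|k|\le M+1$ and $d\le1$. There the length is at least $2\pi/(M+1)$, so the Gagliardo--Nirenberg inequalities hold with constants depending only on $K$. The equation $k''=k-\frac12k^3-v$ gives $|k'|\le C(K)$. By \eqref{eq:var},
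$$
 \partial_td=-2b+7\int kv^3\,ds\le-\|v''\|_{L^2}^2+C(K)\,d .
$$
Hence $\sup d+\int_0^{S'}\|v\|_{H^2}^2\,dt\le C(K,S)\,\eps$. By \eqref{eq:var} again, $ds$ changes by a factor $1+O(\eps^{1/2})$, and $\|k(t)-k(0)\|_{L^2}=O(\eps^{1/2})$. As $k'$ is bounded, $k(t)-k(0)$ is also uniformly small. So $S'=S$ if $\eps$ is small in terms of $K$ and $S$.

We now differentiate
$$b=\int v''^2+(1-\tfrac52k^2)v'^2+(3k^2-\tfrac12k^4+3k'^2)v^2\,ds$$
using \eqref{eq:var}. The result is $-2p$ plus integrals of terms that are cubic in $v$ and its derivatives. Each of these contains at most four derivatives in total, and its coefficient is a polynomial in $k$ and $k'$. By interpolation they are bounded by $C\|v\|_{L^2}\|v\|_{H^4}^2$, and $\|v\|^2_{H^4}\le C(p+d)$. So $\partial_tb\le-p+C(K,S)\eps^{3/2}$ for small $\eps$. Integrating the derivative of $\arctan(b/\eps)$ gives
$$
 \int_0^S\frac{p/\eps}{1+(b/\eps)^2}\,dt\le\pi+C(K,S)\,\eps^{\frac12}\le4 .
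$$
At times with $D\le K$ we have $(b/\eps)^2\le K\Pi$.

Return to the original scale. The compact set $\{t\le t_1:D(t)\le K\}$ is covered by at most $1+t_1/(S\eps^2)$ intervals $[t_0,t_0+S\eps^2]$ that start in it. Therefore
$$
 \int_{\{t\le t_1:\,D\le K\}}\frac\Pi{1+K\Pi}\,dt\le4\eps^2+\frac{4t_1}S .
$$
As $S$ is arbitrary, $1_{\{D\le K\}}\Pi\to0$ locally in measure. A diagonal subsequence converges almost everywhere for all $K$.
\end{proof}

At a time of bounded dissipation the curve is a slowly modulated elastica, in the following sense.

\begin{lemma}\label{lem:average}
Let $t\in I$, and suppose that $D_j(t)\le K$ along a subsequence. Along a further subsequence, $T_j$ converges uniformly in $y$ to some $T=\rho e\in H^1$. Moreover, there are invariant means $\av\cdot=\av\cdot_y$ on $\mathcal O_{T(y)}$ and a function $u(y,z)$ such that for every continuous $\Psi(y,z)$
\begin{gather*}
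 \int\Psi(y,z_j)\,ds\to\int\sigma\av\Psi\,dm,\qquad\int\Psi(y,z_j)\,v_j\,ds\to\int\sigma\av{\Psi u}\,dm,\\
 \liminf_j\int\Psi(y,z_j)\,v_j^2\,ds\ge\int\sigma\av{\Psi u^2}\,dm\qquad\text{if }\Psi\ge0 .
\end{gather*}
In particular $f_m=\beta(\rho)e$ and $T_m=\sigma\av{u\nu}$. If also $\|Lv_j\|_{L^2}\to0$, then for almost every $y$ with $\rho(y)\ne1$ we have $Lu=0$ along each orbit in the support of $\av\cdot_y$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:fixed}, $T_j$ and $z_j$ are bounded. Also $\int|\partial_mT_j|^2dm\le K$, which gives the convergence of $T_j$. Let $\mu_j$ be the image of $ds$ under $y\mapsto(y,z_j(y))$. Along a subsequence $\mu_j$ converges weakly to a measure $\mu$ supported in $\{z\in\mathcal O_{T(y)}\}$. Since $v_j$ is bounded in $L^2(ds)$, we may assume that $v_j\mu_j\to u\mu$ with $u\in L^2(\mu)$. Weighted $L^2$-norms are lower semicontinuous under this convergence.

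For smooth $\phi(y)$ and $\psi(z)$, equation \eqref{eq:ode} gives
$$0=\int\big(\phi\,\psi(z_j)\big)'ds=\int\phi\,X\psi\,d\mu_j+O(\eps_j).$$
So the disintegration of $\mu$ with respect to $y$ consists of invariant measures. The $y$-marginal of $(1+\frac12k^2)\mu$ is $dm$, so that of $\mu$ is $\sigma\,dm$. The formulas for $f_m$ and $T_m$ follow from $df_j=\tau\,ds$ and $dT_j=v_j\nu\,ds$.

Suppose that $\|Lv_j\|_{L^2}\to0$. By interpolation the functions $(\eps_j\partial_s)^iv_j$, $0\le i\le4$, are bounded in $L^2(ds)$. Let $u_i\in L^2(\mu)$ be their limits in the above sense. Integrating the derivative of $\phi\,\psi(z_j)(\eps_j\partial_s)^iv_j$ gives, in the limit,
$$\int\phi\,(u_i\,X\psi+u_{i+1}\psi)\,d\mu=0\qquad(0\le i\le3).$$
We use this for a countable dense set of $\psi$. For almost every $y$ with $\rho\neq1$ it follows that $u_i$ is the $i$-th derivative of $u$ along the orbits in the support of $\av\cdot_y$. The coefficients of $L$ are continuous functions of $z$, so $Lu=0$.
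\end{proof}

\subsection{An almost monotone functional}

The following heuristic motivates the definitions but is not used in the proof. One loop of an elastica with stress $T$, $|T|<1$, contributes $\eps\,a(|T|)$ to $\int(dm-T\cdot d\gamma)$. So the integral of $(dm-T\cdot d\gamma)/a(|T|)$ is $\eps$ times the number of loops, and slow motions preserve it. We do not control $\partial_tT$. We therefore replace $T$ by a free field and minimize.

Fix $P_0\in(0,1)$ so close to $1$ that $\eta:=(1-P_0)/a(P_0)\le\frac1{100}$. Note that $\eta\to0$ as $P_0\to1$. The odd function $r(P)=P/a(P)$ on $(-1,1)$ satisfies
\begin{equation}\label{eq:r}
 \dot r(P)=\frac1{a(P)\,(1-P\beta(P))}>0 .
\end{equation}
Let $R=r(P_0)$, and define an even function $\lambda$ on $[-R,R]$ by
$$\lambda(r(P))=\frac1{a(P)}-\eta .$$
Then $\dot\lambda(r(P))=\beta(P)$, so $\lambda$ is uniformly convex and $|\dot\lambda|<1$. Since $\lambda(R)=R$ and $a(0)=2\sqrt2\,\pi$, we have
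\begin{equation}\label{eq:lambda}
 \lambda(r)\ge\max\{|r|,\tfrac1{10}\}.
\end{equation}
By \eqref{eq:r}, the first inequality in \eqref{eq:h} says that $\dot\beta/\beta\ge\dot r/r$ on $(0,1)$. Hence
\begin{equation}\label{eq:ratio}
 \dot\lambda(r)/r\ \text{ is nondecreasing on }(0,R].
\end{equation}
For $Q\in\R^2$ we put $\lambda(Q)=\lambda(|Q|)$ if $|Q|\le R$, and $\lambda(Q)=\infty$ otherwise.

For $\rho\ge0$ let $P(\rho)\in[-1,1]$ be the solution of $\beta(P)=\beta(\rho)$. Let $\hat P(\rho)$ be its truncation to $[-P_0,P_0]$, and put $q(\rho)=r(\hat P(\rho))$. Then $q(\rho)e$ is the minimizer of $Q\mapsto\lambda(Q)-Q\cdot\beta(\rho)e$.

\begin{lemma}\label{lem:q}
The map $\rho e\mapsto q(\rho)e$ is Lipschitz on $\R^2$. For $\rho>0$ we have
$$
 \frac q\rho\le\lambda(q)+\eta,\qquad\text{and}\qquad(1-\rho\beta)\,\dot q\le\lambda(q)+\eta\quad\text{if }|P(\rho)|\ne P_0 .
$$
\end{lemma}

\begin{proof}
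The function $q$ is a Lipschitz function of $\beta(\rho)$. It is constant near $\rho=1$ and vanishes at $0$. So the first claim follows from Lemma \ref{lem:beta}. We have $\lambda(q)+\eta=1/a(\hat P)$ and $\hat P\le\rho$, which gives the first inequality. If $|P|>P_0$, then $\dot q=0$. If $|P|<P_0$, then $\dot P=\dot\beta(\rho)/\dot\beta(P)$, and \eqref{eq:r} gives
$$
 (1-\rho\beta)\,\dot q=\frac1{a(P)}\,\frac{h(\rho)}{h(P)} .
$$
For $\rho<1$ we have $P=\rho$. For $\rho>1$ we have $h(\rho)\le|\beta(P)|\le h(P)$ by \eqref{eq:h}, and $h(P)>0$.
\end{proof}

Let $\delta>0$. For a number $E>0$ and a closed curve $f$ with $|f_m|\le1$, where $dm=E\,dy$, we define
$$
 \G_\delta(E,f)=\min_{Q\in H^1(\RZ,\R^2)}\int\Big(\lambda(Q)-Q\cdot f_m+\frac\delta2|Q_m|^2\Big)\,dm .
$$
By \eqref{eq:lambda} the integrand is at least $\frac1{10}(1-|f_m|)$, so
\begin{equation}\label{eq:lower}
 E-\Le(f)\le10\,\G_\delta(E,f).
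\end{equation}

\begin{lemma}\label{lem:Q}
The minimizer $Q$ is unique. It solves $\delta Q_{mm}=p-f_m$, where $p$ lies in the subdifferential $\partial\lambda(Q)$ and $|p|\le1$. The function $H=\lambda(Q)-\frac\delta2|Q_m|^2$ satisfies
$$H_m=Q_m\cdot f_m\qquad\text{and}\qquad H\ge0 .$$
If $E_j\to E>0$ and $f_j\to f$ uniformly, then the minima converge and the minimizers converge in $C^1$.
\end{lemma}

\begin{proof}
Uniqueness follows from strict convexity. Let $\lambda_n$ be the $C^1$ extension of $\lambda|_{[0,R]}$ with $\dot\lambda_n(r)=\dot\lambda(R)+n(r-R)$ for $r>R$. The minimizer for $\lambda_n$ solves $\delta Q_{mm}=\nabla\lambda_n(Q)-f_m$. Where $\dot\lambda_n(|Q|)>1$, the function $|Q|^2$ is strictly convex and cannot attain its maximum. So $|\nabla\lambda_n(Q)|\le1$ everywhere. As $n\to\infty$ we obtain a solution of the stated equation, which is the minimizer by convexity. Here $p=\nabla\lambda(Q)+\theta Q$ with $\theta\ge0$, and $\theta=0$ where $|Q|<R$.

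The bound $|Q_{mm}|\le2/\delta$, the weak convergence of $\partial_yf_j$ and uniqueness give the last claim. Since $Q\cdot Q_m=0$ where $|Q|=R$, we have $\lambda(Q)_m=p\cdot Q_m$. This gives the formula for $H_m$.

To prove $H\ge0$, take a point $m_0$ with $Q_m(m_0)\ne0$. Let $\omega=Q_m(m_0)/|Q_m(m_0)|$ and $g=Q\cdot\omega$. We use only $|\delta Q_{mm}-p|\le1$, so we may reverse the direction of $m$ and assume that $g(m_0)\ge0$. Let $m_1>m_0$ be the next zero of $g_m$. On $[m_0,m_1]$ we have $0\le g\le|Q|$, so \eqref{eq:ratio} gives $\delta g_{mm}\ge\dot\lambda(g)-1$. We multiply by $g_m\geq0$ and integrate. With \eqref{eq:lambda} we get
$$
 \frac\delta2|Q_m(m_0)|^2\le\big(\lambda(g)-g\big)(m_0)-\big(\lambda(g)-g\big)(m_1)\le\lambda(Q(m_0)).\qedhere
$$
\end{proof}

The sign of $H$ makes concentrated dissipation harmless, as the next lemma shows.

\begin{lemma}\label{lem:G}
Let $G_j(t)=\G_\delta(E_j(t),f_j(t))$, let $Q$ and $H$ belong to this minimum, and put
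$$F_j=\int\big(v\,Q_m\cdot Z-Hv^2\big)\,ds .$$
Then $G_j$ is locally Lipschitz, $G_j(0)\le C(\eps_j^2+\delta)$, and for almost every $t$
$$
 \partial_tG_j\le F_j+C(\delta)\,\eps_j(1+D_j),\qquad F_j\le C(\delta)\big(1+D_j^{\frac34}\big).
$$
\end{lemma}

\begin{proof}
For the initial bound, use $R\tau$ as a competitor. In the original parameter $x$, with $dm=m_x\,dx$, we minimize
$$\int\Big(\lambda(Q)\,m_x-Q\cdot\partial_x\gamma+\frac\delta2\,\frac{|\partial_xQ|^2}{m_x}\Big)dx .$$
This depends smoothly on $t$, and the minimizers are locally bounded in $H^1$. So $G_j$ is locally Lipschitz. At a point of differentiability its derivative can be computed with the minimizer held fixed. By \eqref{eq:dm}, $dH=Q_m\cdot\tau\,ds$ and \eqref{eq:Z},
\begin{align*}
 \partial_tG_j&=\int H\big(-v^2+\partial_sJ[v]\big)\,ds+\int Q_m\cdot v\nu\,dm\\
 &=-\int Hv^2\,ds+\int Q_m\cdot\big(vZ-(kv\tau)'\big)\,ds
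 =F_j+\eps_j\int kv\,\tau\cdot Q_{mm}\,dm .
\end{align*}
Now use Lemma \ref{lem:fixed}, $|Q_{mm}|\le2/\delta$ and $H\ge0$. The latter also gives $|Q_m|^2\le2R/\delta$.
\end{proof}

It remains to estimate the limit of $F_j$ at a typical time.

\begin{lemma}\label{lem:static}
Consider a limit as in Lemma \ref{lem:average}, with $\|Lv_j\|_{L^2}\to0$. Let $Q^\delta$ and $H^\delta$ belong to $\G_\delta(E(t),f(t))$. Put $W=\sigma\av{uZ}$, $\dd=\sigma\av{u^2}$ and
$$
 \bar D=\int\dd\,dm,\qquad\bar F=\int\big(Q^\delta_m\cdot W-H^\delta\dd\big)\,dm .
$$
Then
$$\bar F\le C(\eta)\bar D\qquad\text{and}\qquad\bar F\le\eta\bar D+C(K)\,o_t(\delta).$$
Here $o_t(\delta)\to0$ as $\delta\to0$, and $o_t$ does not depend on the subsequence chosen at time $t$.
\end{lemma}

\begin{proof}
By \eqref{eq:sigma} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:weights}
 (1+\rho)|T_m|^2\le4\dd,\qquad|W|^2\le C(1+\rho)\,\dd .
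\end{equation}
Let $Q^0(y)$ be the minimizer of $Q\mapsto\lambda(Q)-Q\cdot f_m(y)$. It is determined by $E(t)$ and $f(t)$. Since $f_m=\beta(\rho)e$, we have $Q^0=q(\rho)e$. So $Q^0\in H^1$ and $|Q^0_m|\le C(\eta)|T_m|$ by Lemma \ref{lem:q}.

\emph{Step 1: the first bound.} We have $f_m\in\partial\lambda(Q^0)$, so the monotonicity of $\partial\lambda$ gives $(Q^\delta-Q^0)\cdot Q^\delta_{mm}\ge0$. We multiply by $1+\rho$ and integrate by parts:
$$
 \int(1+\rho)|Q^\delta_m|^2\,dm\le\int\big((1+\rho)|Q^0_m|+2R|\rho_m|\big)|Q^\delta_m|\,dm .
$$
By \eqref{eq:weights}, the left-hand side is therefore at most $C(\eta)\bar D$. The second bound in \eqref{eq:weights} and $H^\delta\ge0$ now give $\bar F\le C(\eta)\bar D$.

\emph{Step 2: the limit $\delta\to0$.} We use $Q^0$ as a competitor. By uniform convexity,
$$c\,\|Q^\delta-Q^0\|_{L^2}^2+\tfrac\delta2\|Q^\delta_m\|^2_{L^2}\le\tfrac\delta2\|Q^0_m\|_{L^2}^2$$
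for some $c>0$. Hence $Q^\delta\to Q^0$ in $H^1$. By \eqref{eq:interp} and $|Q^\delta_{mm}|\le2/\delta$ we have $\delta\|Q^\delta_m\|_{L^\infty}^2=O(\delta^{1/3})$. Thus
$$o_t(\delta):=\|Q^\delta_m-Q^0_m\|_{L^2}+\|H^\delta-\lambda(Q^0)\|_{L^\infty}\to0 .$$
Since $\|W\|_{L^2}+\bar D\le C(K)$, it suffices to prove that almost everywhere
\begin{equation}\label{eq:key}
 Q^0_m\cdot W\le\big(\lambda(Q^0)+\eta\big)\,\dd .
\end{equation}

\emph{Step 3: proof of \eqref{eq:key}.} On the set where $\beta(\rho)=0$ we have $Q^0=0$, hence $Q^0_m=0$ almost everywhere. Elsewhere let $w$ be as in Lemma \ref{lem:jacobi}. Put $M_1=\sigma\av{\sin^2\vartheta}$ and $M_2=\sigma\av{\cos^2\vartheta}$. From $T_m=\sigma\av{u\nu}$ and Bessel's inequality we get
$$
 \rho_m=M_1w_1,\qquad\rho\,e_m=M_2w_2\,e^\bot,\qquad\dd\ge M_1w_1^2+M_2w_2^2 .
$$
Let $\Sigma$ consist of $1$, the zeros of $\ddot a$, and the values of $\rho$ with $|P(\rho)|=P_0$. This set is countable by analyticity. Where $\rho\notin\Sigma$, Lemma \ref{lem:jacobi} gives
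$$
 Q^0_m\cdot W=(1-\rho\beta)\,\dot q\,M_1w_1^2+\frac q\rho\,M_2w_2^2 .
$$
Almost everywhere on $\{\rho\in\Sigma\}$ the derivative of $q(\rho)$ vanishes, so the same formula holds there without its first term. Now \eqref{eq:key} follows from Lemma \ref{lem:q}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:defect}]
Take the subsequence from Lemma \ref{lem:typical}. We may also assume that
$$\omega_K=\lim_j\int_{\{D_j\le K\}}D_j\,dt$$
exists for all $K\in\N$. These numbers increase to a limit $\omega_\infty\le E_0$. Put
$$
 \Phi_{\delta,K}(t)=\limsup_j\,1_{\{D_j(t)\le K\}}\big(F_j(t)-\eta D_j(t)\big)_+ .
$$
We claim that for almost every $t$ and every $K$
\begin{equation}\label{eq:pointwise}
 \lim_j1_{\{D_j\le K\}}\big(F_j-C(\eta)D_j\big)_+=0,\qquad\Phi_{\delta,K}\le C(\eta)K,\qquad\lim_{\delta\to0}\Phi_{\delta,K}=0 .
\end{equation}
For $t\notin I$ this holds because $D_j\le K$ implies $F_j\le C(\delta,K)E_j^{1/2}$. For $t\in I$, every subsequence with $D_j(t)\le K$ has a further subsequence as in Lemma \ref{lem:average}. Along it the minimizers converge in $C^1$. As $H^\delta\geq0$, we get $\limsup F_j\le\bar F$ and $\bar D\le\liminf D_j$. So \eqref{eq:pointwise} follows from Lemmas \ref{lem:typical} and \ref{lem:static}.

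Fix $t_1<\infty$ and integers $K<K'$. We split $[0,t_1]$ into the sets where $D_j\le K$, where $K<D_j\le K'$, and where $D_j>K'$. On the first two, $(F_j)_+$ is bounded independently of $j$, so Fatou's lemma applies. On the third, $(F_j)_+\le C(\delta)K'^{-1/4}D_j$ by Lemma \ref{lem:G}. Letting $j\to\infty$ and then $K'\to\infty$, we obtain
$$
 \limsup_j\,\sup_{[0,t_1]}G_j\le C\delta+\eta E_0+\int_0^{t_1}\Phi_{\delta,K}\,dt+C(\eta)(\omega_\infty-\omega_K).
$$
By \eqref{eq:lower} and Lemma \ref{lem:Q}, ten times the left-hand side bounds both
$$
 \limsup_j\,\sup_{[0,t_1]}\big(E_j-\Le(\gamma_j)\big)\qquad\text{and}\qquad\sup_{I\cap[0,t_1]}\big(E-\Le(f)\big).
$$
These two numbers do not depend on $\delta$, $K$ or $\eta$. We let $\delta\to0$, using \eqref{eq:pointwise} and dominated convergence. Then we let $K\to\infty$ and finally $\eta\to0$. So both numbers vanish. Since $|f_m|\le1$, the equality $\Le(f)=E$ means that $|f_m|=1$ almost everywhere.
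\end{proof}

\section{Convergence to a weak solution}\label{sec:conv}

We keep the subsequence from Theorem \ref{thm:defect}. On $f(t)$ we now have $dm=ds$. Let $\mu_t$ be the image of $ds$ under $f(t)$ for $t\in I$, and let $\mu_t=0$ otherwise.

\begin{theorem}\label{thm:weak}
The family $\mu_t$ is an integral Brakke flow, and $I$ is bounded. There is an open set $U_0\subset I\setminus\{0\}$ of full measure in $I$ on which $f(t)$ is a constant speed parametrization of a classical solution.
\end{theorem}

\subsection{Brakke's inequality}

For almost every $t\in I$ we have $\liminf D_j(t)<\infty$. Consider any limit given by Lemma \ref{lem:average} at such a time. Since $|\beta(\rho)|=|f_m|=1$, we have $\rho\equiv1$. So the means are Dirac masses, $T=f_m$ and $Z=\nu$. Hence $f(t)\in W^{2,2}$, its curvature is $\kappa=u$, and $\int\kappa^2ds\le\liminf D_j(t)$. In particular $\int\kappa^2ds$ is integrable in time.

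Let $\phi(t,\cdot)\ge0$ be a smooth test function on $\R^2$. By \eqref{eq:dm} and \eqref{eq:Z},
$$
 \frac d{dt}\int\phi(t,\gamma_j)\,dm=\mathcal B_j+\eps_j\int kv\,\nabla^2\phi(\tau,\tau)\,ds,
$$
where $\mathcal B_j=\int\partial_t\phi\,dm+\int(v\,\nabla\phi\cdot Z-\phi v^2)\,ds$. The last term is $O(\eps_j(1+D_j))$. Put
$$\mathcal B=\int_{f(t)}\big(\partial_t\phi+\kappa\,\nabla\phi\cdot\nu-\phi\kappa^2\big)\,ds$$
for $t\in I$, and $\mathcal B=0$ otherwise. For almost every $t$ we have $1_{\{D_j\le K\}}(\mathcal B_j-\mathcal B)_+\to0$. This follows from Lemma \ref{lem:average} if $t\in I$, and from $E_j(t)\to0$ if $t\notin I$. Moreover $\mathcal B_j\le C(1+D_j^{3/4})$, and $\{D_j>K\}$ has measure at most $E_0/K$. Letting $j\to\infty$ and then $K\to\infty$, we get
\begin{equation}\label{eq:brakke}
 \mu_{t_2}(\phi(t_2))-\mu_{t_1}(\phi(t_1))\le\int_{t_1}^{t_2}\mathcal B\,dt\qquad\text{for all }0\le t_1<t_2 .
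\end{equation}
The mean curvature of the integral varifold $\mu_t$ is the average of $\kappa\nu$ over the preimages of a point. So \eqref{eq:brakke} and Jensen's inequality give Brakke's inequality. Finally, $\int\kappa^2ds\ge4\pi^2/E_0$ for almost every $t\in I$ by Fenchel's theorem, so $I$ is bounded.

\subsection{Regularity at almost every time}

Let $t_0$ be an interior point of $I$ at which $E$ is continuous and $f(t_0)\in W^{2,2}\subset C^{1,1/2}$. Almost every point of $I$ has these properties. Let $c$ be the mollification of $f(t_0)$ at a small scale $r$. Its distance from $f(t_0)$ is $O(r^{3/2})$ in $C^0$ and $O(r^{1/2})$ in $C^1$, and its curvature is $O(r^{-1/2})$. So the map $(x,\xi)\mapsto c(x)+\xi\nu_c(x)$ immerses the annulus $N=\RZ\times(-r,r)$, and $f(t_0)$ lifts to the graph of a function $\xi_0\in C^{1,1/2}$ in $N$. We give $N$ the induced flat metric.

By \eqref{eq:time} there is $\theta>0$ such that $f_j(t)$ is uniformly close to $f(t_0)$ for $t\in[t_0,t_0+\theta]$ and large $j$. So these curves and their limits lift to a compact part of $N$. The proof of \eqref{eq:brakke} applies to test functions on $N$. Thus the lifted limit is an integral Brakke flow in $N$.

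Choose smooth functions $\xi_n^-<\xi_0<\xi_n^+$ that are bounded in $C^{1,1/2}$ and converge uniformly to $\xi_0$. For graphs in $N$, curve shortening is a scalar quasilinear parabolic equation. By the standard theory (see \cite{Angenent}), after decreasing $\theta$ the graphs of $\xi_n^\pm$ evolve as graphs on $[t_0,t_0+\theta]$. All their derivatives are bounded independently of $n$ away from $t_0$.

We use the avoidance principle \cite[Section 10]{Ilmanen}: an integral Brakke flow that starts in the open region between two disjoint embedded classical solutions stays between them. Everything takes place in a compact part of $N$, so we may complete the metric near the ends. By the Gauss--Bonnet theorem, the area between our two barriers is constant in time. As $n\to\infty$ they therefore subconverge to one classical solution $\Gamma_t$ on $(t_0,t_0+\theta)$, which contains the lift of $f(t)$.

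This lift is homotopic to that of $f(t_0)$, so it is a map of degree one onto $\Gamma_t$. For almost every $t$ it is a $C^1$ immersion, hence a diffeomorphism, and $E(t)=\Le(\Gamma_t)$. Since $E$ is monotone, this equality holds for all $t\in(t_0,t_0+\theta)$. Hence each $f(t)$ parametrizes $\Gamma_t$ with constant speed.

Let $U_0$ be the union of the intervals $(t_0,t_0+\theta)$. Only countably many of the points $t_0$ can lie outside $U_0$. This completes the proof of Theorem \ref{thm:weak}.

\section{Identification of the limit}\label{sec:ident}

Brakke flows are not unique in general, so we compare $f$ with the ramps directly. For smooth maps $g,\bar g:\RZ\to\R^2$ and $0\le\alpha\le1$ let
$$
 A_\alpha(g,\bar g)=\inf_G\int_0^1\!\!\int_{\RZ}\sqrt{|\partial_xG\wedge\partial_rG|^2+\alpha^2|\partial_rG|^2}\;dx\,dr,
$$
where $G$ runs over the smooth homotopies from $g$ to $\bar g$. The integral is the area swept out by the curves $(G(x,r),\alpha x)$. Each $A_\alpha$ is a pseudometric, and $A_\alpha\downarrow A_0$ as $\alpha\downarrow0$. Orientation preserving reparametrizations do not change $A_0$. The linear homotopy and Stokes' theorem give
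\begin{equation}\label{eq:A}
\begin{aligned}
 A_\alpha(g,\bar g)&\le\|g-\bar g\|_{L^\infty}\big(\alpha+\Le(g)+\Le(\bar g)\big),\\
 |[g](\omega)-[\bar g](\omega)|&\le\|d\omega\|_{L^\infty}\,A_0(g,\bar g).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:contraction}
For $\alpha>0$ and $t\ge0$ we have $A_\alpha(S^\alpha_tg,S^\alpha_t\bar g)\le A_\alpha(g,\bar g)$.
\end{lemma}

\begin{proof}
Let each ramp of a homotopy move by its curvature vector $\vec\kappa$. The solutions depend smoothly on the homotopy parameter $r$. Let $V$ be the normal part of their derivative in $r$. By \cite[Lemma 2.1]{DKS}, $\nabla_tV=\nabla_s^2V+(V\cdot\vec\kappa)\vec\kappa$, where $\nabla$ is the normal connection, and $\partial_t(ds)=-|\vec\kappa|^2ds$. For $\theta>0$ the function $\psi=(|V|^2+\theta)^{1/2}$ therefore satisfies $\partial_t\psi\le\partial_s^2\psi+|\vec\kappa|^2\psi$. So $\int\psi\,ds$ does not increase. Letting $\theta\to0$ shows that the area $\int_0^1\int|V|\,ds\,dr$ does not increase.
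\end{proof}

\begin{lemma}\label{lem:same}
For every $t\ge0$ the limits $\lim_j[\gamma_j(t)]$ and $\lim_{\alpha\downarrow0}[S^\alpha_t\gamma_0]$ exist and agree.
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality and the energy identities, the area swept out by $\gamma_j$ or by the ramps during a set $\mathcal T$ of times is at most
\begin{equation}\label{eq:swept}
 (E_0+1)\,|\mathcal T|^{\frac12}.
\end{equation}
So both families of currents are equicontinuous in $t$. It is therefore enough to consider $t$ in $U_1=U_0\cup(\sup I,\infty)$, which is open and has full measure.

Choose disjoint intervals $[b_i,c_i]\subset U_1$, $i=1,\dots,n$, in increasing order and with $c_n=t$. Put $c_0=0$, and let $\mathcal T$ be the union of the gaps $(c_{i-1},b_i)$. We can make $|\mathcal T|$ as small as we wish.

Put $g(0)=\gamma_0$. On intervals in $U_0$, let $g$ be the classical solution $f$, reparametrized so that $\partial_tg=\partial_x^2g/|\partial_xg|^2$. On intervals after $\sup I$, let $g$ be a constant map. The maps $S^\alpha_t$ are the solution operators of
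$$\partial_tg=\frac{\partial_x^2g}{\alpha^2+|\partial_xg|^2}.$$
They fix constant maps. Near a regular solution the equation is uniformly parabolic and depends smoothly on $\alpha$. In both cases $S^\alpha_{c_i-b_i}g(b_i)\to g(c_i)$ in $C^1$ as $\alpha\to0$. Put $\Delta_\alpha(t)=A_\alpha(S^\alpha_t\gamma_0,g(t))$. By Lemma \ref{lem:contraction} and \eqref{eq:A},
$$\Delta_\alpha(c_i)\le\Delta_\alpha(b_i)+o(1).$$
Across a gap the triangle inequality gives
$$
 \Delta_\alpha(b_i)\le\Delta_\alpha(c_{i-1})+A_\alpha\big(S^\alpha_{c_{i-1}}\gamma_0,S^\alpha_{b_i}\gamma_0\big)+A_0\big(g(c_{i-1}),g(b_i)\big)+o(1).
$$
By \eqref{eq:A} we have $A_0(\gamma_j,g)\to0$ at each of the times $b_i$ and $c_i$. After $\sup I$ this uses that $\Le(\gamma_j)\to0$ and that $A_0$ vanishes on pairs of constant maps. So $A_0(g(c_{i-1}),g(b_i))$ is at most the lower limit of the area swept out by $\gamma_j$ during the gap. Summing over $i$ and using \eqref{eq:swept}, we get
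$$\limsup_{\alpha\downarrow0}A_0\big(S^\alpha_t\gamma_0,g(t)\big)\le2(E_0+1)\,|\mathcal T|^{\frac12}.$$
Hence both limits in the statement equal $[g(t)]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Every sequence $\eps_j\to0$ has a subsequence to which the results above apply. Part (i) follows from Theorem \ref{thm:defect}, because $I$ is bounded and $E_j$ is nonincreasing. Part (ii) follows from Lemma \ref{lem:same}, since the limit of the ramps does not depend on the sequence.

For (iii), recall that the curves of a classical solution are real analytic at interior times \cite{Friedman}. Let $c$ and $\bar c$ be closed analytic curves parametrized by arc-length. If they meet for infinitely many pairs of parameters modulo their periods, then $\bar c(s)=c(s_0\pm s)$ for some $s_0$. The identity $c(s)=c(s_0-s)$ is impossible, as it forces $\partial_sc(s_0/2)=0$. So $c$ covers, always in the same direction, a curve with finitely many multiple points. It follows that $[c]\ne0$, and that $[c]$ determines $c$ up to the base point.

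Thus $\Gamma_t$ is well defined for $t\in U$, and $C_t\ne0$ there. We have $C_t=[f(t)]$ on $I$ and $C_t=0$ outside $I$. Hence $U_0\subset U\subset(0,\sup I)$. So $t_*:=\sup I=\sup U$ does not depend on the sequence, and $U$ has full measure in $(0,t_*)$. For small $t>0$ the ramps converge to the classical solution starting from $\gamma_0$, so $t_*>0$.

On $U_0$ the curve $f(t)$ parametrizes $\Gamma_t$ with constant speed. The monotone function $E$ therefore agrees with the continuous function $\Le(\Gamma_t)$ almost everywhere on $U$, and hence everywhere on $U$. By \eqref{eq:time}, $f$ is continuous on $U$. So $f(t)$ parametrizes $\Gamma_t$ with constant speed for all $t\in U$.

Since $E_j-\Le(\gamma_j)\to0$, the normalized arc-length of $f_j(t)$ converges uniformly to $y$. Hence the constant speed parametrizations of $\gamma_j(t)$ based at $y=0$ converge uniformly to $f(t)$. Their speeds converge as well. So they converge in $W^{1,2}$, and by the Lipschitz bound in every $W^{1,p}$ with $p<\infty$. As the sequence was arbitrary, this proves (iii). Part (iv) is contained in Theorem \ref{thm:weak}.
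\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} G. Alberti and S. M\"uller, \emph{A new approach to variational problems with multiple scales}, Comm. Pure Appl. Math. 54 (2001), 761--825.

\bibitem{AG} S. J. Altschuler and M. A. Grayson, \emph{Shortening space curves and flow through singularities}, J. Differential Geom. 35 (1992), 283--298.

\bibitem{Angenent} S. Angenent, \emph{Parabolic equations for curves on surfaces, I and II}, Ann. of Math. 132 (1990), 451--483, and 133 (1991), 171--215.

\bibitem{BLNS1} G. Bellettini, V. Lorenzini, M. Novaga and R. Scala, \emph{A fourth-order regularization of the curvature flow of immersed plane curves with Dirichlet boundary conditions}, arXiv:2601.04385.

\bibitem{BLNS2} G. Bellettini, V. Lorenzini, M. Novaga and R. Scala, \emph{Concentration effects and $\Gamma$-limit for the elastica functional for open and closed curves}, arXiv:2605.10134.

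\bibitem{BMN} G. Bellettini, C. Mantegazza and M. Novaga, \emph{Singular perturbations of mean curvature flow}, J. Differential Geom. 75 (2007), 403--431.

\bibitem{BHV} S. Blatt, C. Hopper and N. Vorderobermeier, \emph{A regularized gradient flow for the $p$-elastic energy}, Adv. Nonlinear Anal. 11 (2022), 1383--1411.

\bibitem{Brakke} K. A. Brakke, \emph{The motion of a surface by its mean curvature}, Princeton University Press, 1978.

\bibitem{Deckelnick} K. Deckelnick, \emph{Weak solutions of the curve shortening flow}, Calc. Var. Partial Differential Equations 5 (1997), 489--510.

\bibitem{DeGiorgi} E. De Giorgi, \emph{Congetture riguardanti alcuni problemi di evoluzione}, Duke Math. J. 81 (1996), 255--268.

\bibitem{DKS} G. Dziuk, E. Kuwert and R. Sch\"atzle, \emph{Evolution of elastic curves in $\R^n$: existence and computation}, SIAM J. Math. Anal. 33 (2002), 1228--1245.

\bibitem{EM} M. Eminenti and C. Mantegazza, \emph{Some properties of the distance function and a conjecture of De Giorgi}, J. Geom. Anal. 14 (2004), 267--279.

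\bibitem{Friedman} A. Friedman, \emph{On the regularity of the solutions of nonlinear elliptic and parabolic systems of partial differential equations}, J. Math. Mech. 7 (1958), 43--59.

\bibitem{Ilmanen} T. Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. 108 (1994), no. 520.

\bibitem{Mantegazza} C. Mantegazza, \emph{Smooth geometric evolutions of hypersurfaces}, Geom. Funct. Anal. 12 (2002), 138--182.

\bibitem{Perelman} G. Perelman, \emph{Finite extinction time for the solutions to the Ricci flow on certain three-manifolds}, arXiv:math/0307245.

\bibitem{Polden} A. Polden, \emph{Curves and surfaces of least total curvature and fourth-order flows}, Ph.D. thesis, Universit\"at T\"ubingen, 1996.

\bibitem{Whitham} G. B. Whitham, \emph{Linear and nonlinear waves}, Wiley, 1974.

\bibitem{ZOKA} Y. Zhang, C. Olson, I. Khan and S. Angenent, \emph{Nonconvex ancient solutions to curve shortening flow}, arXiv:2204.05253.

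\end{thebibliography}

\end{document}
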